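\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\bD}{\mathbf D}
\newcommand{\e}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Global solutions and modified scattering for self-gravitating liquid
bodies of variable density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove global existence for an open set of analytic data for the three
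dimensional incompressible Euler--Poisson system with a free boundary. The
liquid is initially thin and spreads rapidly. No symmetry is imposed, and its
curvature, vorticity and density variation may be large. The body converges,
after rescaling, to a curved sheet whose gravitational field produces a
logarithmic correction to the particle paths. As a consequence, every
Dirichlet--Riemann ellipsoid with two linearly growing axes is nonlinearly
stable under analytic perturbations of its shape, velocity and density. This
includes all of Dirichlet's rotating spheroids of positive energy. The proof
rests on estimates for the pressure and for the Newtonian field that remain
effective up to the rim of the body as its thickness tends to zero.
\end{abstract}

\section{Introduction}

An ideal liquid occupying a bounded region $\Omega(t)\subset\R^3$, surrounded
by vacuum and subject to its own gravity, satisfies
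\begin{equation}\label{EP}
\varrho(\partial_t\bu+\bu\cdot\nabla\bu)+\nabla p=\varrho\,\mathbf g,\qquad
\partial_t\varrho+\bu\cdot\nabla\varrho=0,\qquad \dv\bu=0
\quad\text{in }\Omega(t).
\end{equation}
Here $\bu$ is the velocity, $\varrho>0$ the density, $p$ the pressure, and
\begin{equation}
\mathbf g(t,x)=-G\int_{\Omega(t)}\cK(x-\tilde x)\varrho(t,\tilde x)\,d\tilde x,
\qquad \cK(x)=\frac{x}{|x|^3}.
\end{equation}
The boundary conditions are
\begin{equation}\label{BC}
p=0\ \text{ on }\partial\Omega(t),\qquad
\partial\Omega(t)\text{ moves with the velocity }\bu .
\end{equation}
Gravitation corresponds to $G>0$, but we allow any $G\in\R$.

This is the classical model of a fluid planet. Equilibrium figures and
ellipsoidal motions provide special global solutions. To our knowledge, it has
remained open whether \eqref{EP}--\eqref{BC} has any open set of data leading to
global solutions, and whether any ellipsoidal motion is stable for all time as
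a solution of the free boundary problem. We answer both questions affirmatively
in the analytic class.

\subsection{Existence Theories for Liquid Bodies}

For $G=0$ and constant density, local well-posedness in Sobolev spaces holds
under the Taylor sign condition $\partial_{\mathbf n}p<0$
\cite{Wu99,Lin,CS}, and can fail without it \cite{Ebin}. The local theory with
self-gravity is due to Lindblad--Nordgren \cite{LN} and Nordgren \cite{Nor}.
The closest long time result is that of Bieri--Miao--Shahshahani--Wu
\cite{BMSW}: irrotational perturbations of size $\delta$ of a planar
self-gravitating disc exist for a time of order $\delta^{-2}$. The global
results \cite{GMS,Wu11} for water waves concern small irrotational disturbances
of an unbounded ocean. For variable density without a free boundary, global
solutions are known in two dimensions near the Couette flow \cite{CWZZ}; see
also \cite{Sul}.

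For gases, expansion is a well established route to global existence, going
back to Serre \cite{Serre} and Grassin \cite{Gra}. Sideris \cite{Sid} studied
affine motions of both gases and liquids surrounded by vacuum. Their stability
in the gaseous case was proved by Had\v zi\'c--Jang \cite{HJ1} and
Shkoller--Sideris \cite{SS}, and self-gravitating gases were treated in
\cite{HJ2,HJL}. In these works the gas expands in every direction and its
density decays. A liquid keeps its volume, so it must be compressed in some
direction, and the source $4\pi G\varrho$ of its field never decays.

\subsection{Ellipsoidal Motion}

Let $B$ be the unit ball. Dirichlet \cite{Dir} and Riemann \cite{Rie} studied
the solutions with $\varrho=1$, particle paths $x=A(t)y$, $y\in B$, and pressure
$p=\frac12\varpi(t)(1-|y|^2)$; see \cite{Cha}. After scaling, $\det A=1$, and
\begin{equation}\label{ODE}
A''=\varpi A^{-\top}-2\pi G\,\mathcal N A,\qquad
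\mathcal N=\int_0^\infty\frac{(AA^\top+\lambda)^{-1}\,d\lambda}
{\det(AA^\top+\lambda)^{1/2}},\qquad
\varpi=\frac{\tr\big((A'A^{-1})^2\big)+4\pi G}{|A^{-1}|^2}.
\end{equation}
Here $|\cdot|$ is the Hilbert--Schmidt norm, and $\tr\mathcal N=2$. The energy
\[
E=\tfrac12|A'|^2-2\pi G\int_0^\infty\det(AA^\top+\lambda)^{-1/2}d\lambda
\]
is conserved and the integral lies in $(0,2]$. Thus $A$ is global and $A'$ is
bounded. We call $A$ \emph{escaping} if $A(t)/t$ converges as $t\to\infty$ to a
matrix of rank two, the largest possible rank.

\begin{remark}
For $G\ge0$, every rotating spheroid of positive energy is escaping. Let
$A=\diag(bO_\vartheta,b^{-2})$, where $O_\vartheta$ is a plane rotation and the
conserved quantity $j=b^2\vartheta'$ is nonzero. Then
\[
b^2(1+2b^{-6})b'^2=Eb^2-j^2+2\pi G\int_0^\infty
\frac{b^2\,d\lambda}{(b^2+\lambda)(b^{-4}+\lambda)^{1/2}}.
\]
For $E>0$ the right side has positive derivative in $b$ and increases from
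$-j^2$ to $\infty$. Hence $b$ has at most one turning point, and
$b(t)/t\to\sqrt E$.
\end{remark}

\begin{lemma}\label{L:A}
If $A$ is escaping, then $Z:=A'-A/t=O(t^{-3/4})$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The singular values of $A$ satisfy $\alpha_1,\alpha_2\sim t$ and
$\alpha_3\sim t^{-2}$. At a given time use orthonormal bases in which $A$ is
diagonal. Off the diagonal, $A'$ and $Z$ agree. Since $\tr(A'A^{-1})=0$, we have
$A'_{33}/\alpha_3=O(t^{-1})$. Therefore
\[
\tr\big((A'A^{-1})^2\big)=\sum_{i,j}\frac{A'_{ij}A'_{ji}}{\alpha_i\alpha_j}
=O(t^{-2}+t|Z|^2).
\]
Also $\mathcal N_{11},\mathcal N_{22}=O(t^{-3})$ and $\mathcal N_{33}\le2$, so
$\mathcal NA=O(t^{-2})$. By \eqref{ODE},
\[
|(tZ)'|=t|A''|\le C(t^{-1}+|Z|^2).
\]
Thus $Z$ is Lipschitz in the variable $\log t$. Its primitive in this variable
is $A/t$, which converges, so $Z\to0$. For large $t$ we obtain
$|(tZ)'|\le C/t+|tZ|/(4t)$, and Gronwall's inequality gives $tZ=O(t^{1/4})$.
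\end{proof}

\section{Formulation and Main Global Existence Results}

\subsection{Comoving Coordinates}

As in the projective change of variables of \cite{Serre}, set
\[
s=1/t,\qquad Y=x/t,\qquad u=x-t\bu .
\]
Along a particle path $dY/ds=u$ and $du/ds=t^3\,d\bu/dt$. Incompressibility
becomes $\dv_Yu=3/s$. Write $y=(y',z)\in\R^2\times\R$. We parametrize
$t^{-1}\Omega(t)$ over $B$ by
\begin{equation}\label{frame}
\Theta(s,y)=\big(\phi(s,y'),\ h(s,y')+\e\,k(s,y')z\big),\qquad \e=s^3 .
\end{equation}
This map keeps vertical lines vertical. It is not the flow map. Let
$\Lambda=\diag(1,1,\e)$ and $\nabla_\e=(\e\partial_1,\e\partial_2,\partial_z)$.
Then $D\Theta=M\Lambda$, where
\begin{equation}\label{M}
M=\begin{pmatrix}D\phi&0\\ Dh+\e zDk&k\end{pmatrix},\qquad
J:=\det M=k\det D\phi .
\end{equation}
The chain rule and the Piola identity give
\begin{equation}\label{chain}
\e\nabla_Y=M^{-\top}\nabla_\e,\qquad \e J\dv_YF=\nabla_\e\cdot(JM^{-1}F).
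\end{equation}
For a function $f$ on $B$ put
$\widehat f(y,\tilde y)=\int_0^1f(y+\theta(\tilde y-y))\,d\theta$, and define
\begin{equation}\label{Gdef}
\cG[M,\mu](y)=-G\int_B\cK\big(\widehat M(y,\tilde y)\Lambda(y-\tilde y)\big)
\mu(\tilde y)\,d\tilde y .
\end{equation}
For $M$ as in \eqref{M}, the argument of $\cK$ is $\Theta(y)-\Theta(\tilde y)$.

Regard $u$, $\rho=\varrho$ and $q=t^5p$ as functions of $(s,y)$. Let $U=dy/ds$
be the particle velocity in these coordinates, and
$\bD=\partial_s+U\cdot\nabla$. Since $dx=J\,dy$, the problem
\eqref{EP}--\eqref{BC} reads
\begin{gather}
\bD\Theta=u,\qquad \dv_Yu=3/s,\qquad U\cdot y=q=0\ \text{ on }\partial B,
\label{kin}\\
\bD\rho=0,\qquad
\bD u=-\rho^{-1}M^{-\top}\nabla_\e q+s^{-1}\cG[M,\rho J].\label{dyn}
\end{gather}

\subsection{Notation}

Let $B_a$ be the $a$-neighborhood of $B$ in $\mathbb C^3$, and let $|f|_a$ be
the supremum on $B_a$ of the holomorphic extension of $f$. We call $f$
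\emph{analytic} if $|f|_a<\infty$ for some $a>0$. A time dependent function is
\emph{uniformly analytic} if it is continuous and $|f|_a$ is bounded in time for
some $a>0$. An \emph{analytic solution} is one whose flow map
$X(t,\cdot):\bar B\to\overline{\Omega(t)}$ is an orientation preserving
diffeomorphism, with $X$, $\partial_tX$, $\partial_t^2X$, $\varrho\circ X$ and
$p\circ X$ uniformly analytic on compact time intervals.

Functions of $y'$ are viewed as functions on $B$. With $\ell=(1-|y'|^2)^{1/2}$,
let
\[
\bar f(y')=\frac1{2\ell}\int_{-\ell}^{\ell}f(y',z)\,dz,
\]
and define $\cI f$ by $\partial_z\cI f=f$ and $\overline{\cI f}=0$. The boundary
values of $f$ are
\begin{equation}\label{trace}
f(y',\pm\ell)=f^e\pm\ell f^o,\qquad f^e=\bar f+\overline{z\partial_zf},\qquad
f^o=\overline{\partial_zf}.
\end{equation}

\subsection{Analytic Norms}

Let $\cP_n$ be the polynomials of degree at most $n$, and let $\pi_n$ be the
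orthogonal projection of $L^2(B)$ onto $\cP_n\ominus\cP_{n-1}$. Fix a time
interval $I$, a number $\sigma_*\in(0,1]$ and a continuous function
$\sigma:I\to[\sigma_*,2\sigma_*]$. For $m=3,4$, let $\cA^m$ be the Banach space
of continuous $f:I\to L^2(B)$ with
\begin{equation}
\|f\|_m=\sum_{n\ge0}(1+n)^m[f]_n<\infty,\qquad
[f]_n=\sup_{s\in I}e^{\sigma(s)n}\|\pi_nf(s)\|_{L^2}.
\end{equation}

\subsection{Main Theorems}

A \emph{profile} is an analytic quadruple
$\Psi_*=(\phi_*(y'),h_*(y'),k_*(y'),\rho_*(y))$ such that
\[
D\phi_*+D\phi_*^\top>0,\qquad k_*>0,\qquad \rho_*>0\qquad\text{on }\bar B .
\]
No smallness is required of it.

\begin{theorem}[Global existence]\label{T1}
Fix $G\in\R$, $a,R>0$, and a profile with $|\Psi_*|_a<\infty$. There are
$r,T_0,C>0$ with the following property. Let $T\ge T_0$, let
$\Psi_0=(\phi_0,h_0,k_0,\rho_0)$ be a profile with $|\Psi_0-\Psi_*|_a\le r$, and
put
\[
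X_0(y)=\big(T\phi_0(y'),\ Th_0(y')+T^{-2}k_0(y')z\big).
\]
At time $T$ prescribe the domain $X_0(B)$, the density $\rho_0\circ X_0^{-1}$,
and any divergence free velocity $\bu_0$ with
\begin{equation}\label{udata}
|\bu_0\circ X_0-X_0/T|_a\le RT^{-1/2}.
\end{equation}
Then \eqref{EP}--\eqref{BC} has a unique analytic solution on $[T,\infty)$, and
the following hold.
\begin{enumerate}
\item[(i)] $t^{-1}\Omega(t)$ is parametrized by \eqref{frame}, and for $t\ge T$
\[
\|(\phi,h,k)-(\phi_0,h_0,k_0)\|_{C^1}\le CT^{-1/2}\log T,\qquad
|\partial_t^2X|\le Ct^{-2}\log t .
\]
\item[(ii)] There are smooth maps $V,\Gamma,X_\infty:\bar B\to\R^3$ such that,
in every $C^j(\bar B)$,
\begin{equation}\label{scat}
X(t)=tV-\Gamma\log t+X_\infty+O(t^{-1/3}).
\end{equation}
The image of $V$ is an embedded two dimensional disc. The map $\Gamma$ is the
principal value gravitational field of this disc: it is a function of $V$, and
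for all $\psi\in C^1(\R^3)$
\begin{equation}\label{Gamma}
\int_B\psi(V)\Gamma\,d\mathsf m=-\frac G2\iint_{B\times B}
\big(\psi(V)-\psi(\tilde V)\big)\cK(V-\tilde V)\,d\mathsf m\,d\tilde{\mathsf m}.
\end{equation}
Here $\mathsf m$ is the mass measure on particle labels, and a tilde marks the
second variable.
\item[(iii)] If $G>0$, then $p>0$ in $\Omega(t)$ and $\partial_{\mathbf n}p<0$ on
$\partial\Omega(t)$ for all large $t$. If $R$ is small enough, this holds for all
$t\ge T$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Stability of escaping ellipsoids]\label{T2}
Let $A$ be an escaping solution of \eqref{ODE}, and let $a,\eta>0$. There is
$\delta>0$ such that all data with divergence free velocity and
\begin{equation}\label{close}
|X(0)-A(0)y|_a+|\partial_tX(0)-A'(0)y|_a+|\varrho\circ X(0)-1|_a\le\delta
\end{equation}
generate a unique analytic solution on $[0,\infty)$, and
\[
\sup_{t\ge0,\ y\in B}|\partial_tX(t,y)-A'(t)y|\le\eta .
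\]
After a rotation of space, the solution is covered by Theorem \ref{T1} from some
time on.
\end{theorem}

\begin{remark}
The equations are autonomous, so $T$ only measures how thin the body is. The
velocity given by $\bu_0\circ X_0=X_0/T-3T^{-3}k_0ze_3$ is admissible for large
$T$, and \eqref{udata} allows vorticity of size $T^{3/2}$. The special form of
$X_0$ is preserved, after relabeling, by small analytic perturbations of the
domain (Lemma \ref{L:normal}). Taking $\psi$ linear in \eqref{Gamma} gives
$\int V\cdot\Gamma\,d\mathsf m=-\frac G2\iint|V-\tilde V|^{-1}
d\mathsf m\,d\tilde{\mathsf m}$. Thus the logarithm in \eqref{scat} is present
whenever $G\ne0$.
\end{remark}

\begin{remark}
Analyticity is used throughout the proof. Heuristically some such assumption is
to be expected, since thin layers are subject to Jeans and shear instabilities.
We make no claim about Sobolev data or about ellipsoids that do not escape.
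\end{remark}

There are three difficulties. First, the pressure equation loses its horizontal
ellipticity as $\e\to0$, and the vertical fibers shrink to points at the rim.
Second, the Newtonian field degenerates to a singular integral over a curved
sheet with an edge. We treat both by observing that the relevant operators are
sums of operators that map polynomials to polynomials. For such operators an
$L^2$ bound implies a bound in $\cA^m$. The underlying algebraic facts for
ellipsoids are classical: see Khavinson--Shapiro \cite{KS} for the Dirichlet
problem, and Ferrers \cite{Fer} and Dyson \cite{Dys} for the potential.

Third, gravity enters \eqref{dyn} with the nonintegrable factor $s^{-1}$, and it
costs a derivative of $\Theta$. We work with $s^{1/2}u$, which distributes this
factor between the kinematic and the dynamic equations. Fractional time weights
play a similar part for gases in \cite{SS,Ric}. The argument then closes with a
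decreasing radius of analyticity, in the tradition of Ovsyannikov and Nishida
\cite{Ovs,Nis}, in norms modeled on those of Duchon--Robert \cite{DR}.

Section \ref{S:calc} develops the calculus in $\cA^m$. Sections \ref{S:p} and
\ref{S:g} estimate the pressure and the field. Theorem \ref{T1} is proved in
Sections \ref{S:ex} and \ref{S:as}, and Theorem \ref{T2} in Section \ref{S:st}.

\section{Polynomial Calculus}\label{S:calc}

Constants may depend on $\sigma_*$, but not on $I$ or on the function $\sigma$.
Markov's inequality $\|\nabla P\|_{L^\infty(B)}\le n^2\|P\|_{L^\infty(B)}$ on
$\cP_n$ implies
\begin{equation}\label{Nik}
\|P\|_{L^\infty}\le C(1+n)^3\|P\|_{L^2},\qquad P\in\cP_n .
\end{equation}
We also use the Bernstein--Walsh theorem \cite{Sic} for $\mathsf E=\bar B$ and
$\mathsf E=\bar B\times\bar B$, in the following form.
\begin{enumerate}
\item[(a)] Given $a>0$ there are $c,C>0$ such that, if $f$ is holomorphic and
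bounded by $1$ on the complex $a$-neighborhood of $\mathsf E$, then the component
of degree $n$ in its orthogonal polynomial expansion is bounded on $\mathsf E$ by
$Ce^{-cn}$.
\item[(b)] Given $c>0$ there is $a>0$ such that
$|P|_a\le e^{cn}\|P\|_{L^\infty(B)}$ for all $n$ and $P\in\cP_n$.
\end{enumerate}
Consequently
\begin{equation}\label{embed}
\|f\|_4\le C\sup_I|f|_a,\qquad \sup_I|f|_{a'}\le C\|f\|_3 ,
\end{equation}
the first if $\sigma_*$ is small in terms of $a$, the second if $a'$ is small in
terms of $\sigma_*$. In particular $\|f\|_3$ controls every $C^j(\bar B)$ norm.
Summing a geometric series gives
\begin{equation}\label{basic}
\|P\|_m\le C(1+n)^m\sup_Ie^{\sigma(s)n}\|P(s)\|_{L^2}
\qquad\text{if }P(s)\in\cP_n\text{ for all }s.
\end{equation}

\begin{lemma}\label{L:transfer}
Let $\mathcal T$ be a $j$-linear operator from polynomials to polynomials,
depending continuously on $s\in I$. Suppose that
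$\deg\mathcal T(P_1,\dots,P_j)\le l+\sum\deg P_i$ and that, for every $i$,
\[
\|\mathcal T(P_1,\dots,P_j)\|_{L^2}\le
C_{\mathcal T}\|P_i\|_{L^2}\prod_{i'\ne i}\|P_{i'}\|_{L^\infty}.
\]
Then $\mathcal T$ extends to $\cA^m$, $m=3,4$, and
$\|\mathcal T(f_1,\dots,f_j)\|_m\le
C^jC_{\mathcal T}e^{3\sigma_*l}\prod\|f_i\|_m$.
\end{lemma}

\begin{proof}
Apply \eqref{basic} to $\mathcal T(\pi_{n_1}f_1,\dots,\pi_{n_j}f_j)$ with
$n=l+\sum n_i$. If $n_i$ is the largest index, then $1+n\le j(1+l)(1+n_i)$.
Estimate that factor in $L^2$ and the others by \eqref{Nik}. The term is at most
\[
C^jC_{\mathcal T}\,j^m(1+l)^me^{2\sigma_*l}\prod_i(1+n_i)^m[f_i]_{n_i}.
\]
Now sum over $n_1,\dots,n_j$.
\end{proof}

Thus $\cA^m$ is an algebra. The maps $f\mapsto\bar f$ and $\cI$ are bounded on
$\cA^m$, since they are bounded on $L^2$ and send $\cP_n$ to $\cP_n$ and
$\cP_{n+1}$ respectively.

\begin{lemma}\label{L:der}
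$\|\nabla f\|_3\le C\|f\|_4$.
\end{lemma}

\begin{proof}
Let $P=\pi_nP$. Since $y\cdot\nabla P-nP\in\cP_{n-1}$,
\[
\int_{\partial B}P^2=\int_B\dv(yP^2)=(2n+3)\|P\|_{L^2}^2 .
\]
If $P_1=\pi_jP_1$ with $j<n$, then
$\int_BP_1\partial_iP=\int_{\partial B}y_iPP_1$. Hence
$\|\pi_j\partial_iP\|_{L^2}\le(2n+3)\|P\|_{L^2}$, and
$[\partial_if]_j\le\sum_{n>j}(2n+3)e^{-\sigma_*(n-j)}[f]_n$. Multiply by
$(1+j)^3$ and sum.
\end{proof}

\begin{lemma}\label{L:int}
Let $s_0\in I$ be an endpoint of $I$, and let $\kappa>0$ be continuous with
$\kappa_0=\int_I\kappa<\infty$. Choose
$\sigma(s)=\sigma_*\big(2-\kappa_0^{-1}|\int_{s_0}^s\kappa|\big)$. If $\beta$ is
continuous and $|\beta|\le1$ on the range of integration, then
\[
\Big\|\int_{s_0}^s\beta(s,s')\kappa(s')f(s')\,ds'\Big\|_4\le C\kappa_0\|f\|_3 .
\]
\end{lemma}

\begin{proof}
We have $|\int_{s_0}^s\kappa(s')e^{(\sigma(s)-\sigma(s'))n}ds'|
\le\kappa_0\min\{1,(\sigma_*n)^{-1}\}$.
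\end{proof}

Call a map on a ball in a product of these spaces \emph{regular} if it is $C^1$
and it and its derivative are bounded. The radius and the bounds must not depend
on $I$, on $\sigma$, or on the function $\e$ below. Sums, products and
compositions of regular maps are regular. By the Neumann series, so is inversion
near an invertible element of $\cA^3$.

\section{Pressure Estimates}\label{S:p}

In this section and the next, $\e:I\to(0,1]$ is any continuous function.

\begin{proposition}\label{P:p}
Let $K_*$ be a uniformly analytic, uniformly positive definite symmetric matrix
function, and let $\sigma_*$ be small. For $K$ near $K_*$ in $\cA^3$ and
$F\in\cA^3$, the solution of
\begin{equation}\label{Dir}
-\nabla_\e\cdot(K\nabla_\e q)=\nabla_\e\cdot F,\qquad q|_{\partial B}=0,
\end{equation}
satisfies $\|q\|_3+\|\nabla_\e q\|_3\le C\|F\|_3$. The map
$(K,F)\mapsto\nabla_\e q\in\cA^3$ is regular for $F$ in any fixed ball. If $K_*$
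does not depend on $y$, no smallness of $\sigma_*$ is needed.
\end{proposition}

A scalar right side $f$ is covered by taking $F=(\cI f)e_3$.

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(B)^3$ onto the closed subspace
$\nabla_\e H^1_0(B)$. The map
$P\mapsto\nabla_\e\cdot\nabla_\e\big((1-|y|^2)P\big)$ sends $\cP_n$ to itself. It
is injective, hence bijective. It follows that $\Pi$ preserves $\cP_n^3$ and
depends continuously on $\e$ there. By Lemma \ref{L:transfer}, $\Pi$ is bounded
on $\cA^3$ independently of $\e$.

For any $c>0$, the function $q$ solves \eqref{Dir} exactly when
$H=\nabla_\e q$ solves
\begin{equation}\label{H}
H-\Pi\big((\Id-cK)H\big)=-c\,\Pi F ,
\end{equation}
and every solution of \eqref{H} lies in $\nabla_\e H_0^1$. Choose $c$ so that
$S=\Id-cK_*$ has operator norm uniformly less than $1$. Expand $S$ in orthogonal
polynomials and merge a long initial segment into one term. By (a), for small
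$\sigma_*$ we obtain
\[
S=\sum_lS_l,\qquad \deg S_l\le l,\qquad
\theta:=\sum_le^{3\sigma_*l}\sup_{I\times B}\|S_l\|_{\rm op}<1 .
\]
If $K_*$ does not depend on $y$, only $l=0$ occurs. The polynomial
$\Pi S_{l_j}\cdots\Pi S_{l_1}\pi_nH$ has degree at most $n+\sum l_i$, and $\Pi$
has norm one on $L^2$. A single application of \eqref{basic} bounds its
$\cA^3$ norm by
\[
C(1+n)^3[H]_n\prod_ie^{3\sigma_*l_i}\sup\|S_{l_i}\|_{\rm op},
\]
with $C$ independent of $j$. Hence $\|(\Pi S)^jH\|_3\le C\theta^j\|H\|_3$, and
$\Id-\Pi S$ is invertible on $\cA^3$. A second Neumann series, in $K-K_*$, solves
\eqref{H} and gives regularity. Finally $q=\cI H_3-\overline{zH_3}$ by
\eqref{trace}, which bounds $\|q\|_3$.
\end{proof}

\section{Gravity Estimates}\label{S:g}

\begin{proposition}\label{P:g}
Let $M_*$ be a uniformly analytic matrix function such that $\widehat M_*$ has a
bounded inverse on $I\times\bar B\times\bar B$, and let $\sigma_*$ be small.
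Then
\[
(M,\mu)\longmapsto\cG[M,\mu]/\log(2/\e)
\]
is regular from $\cA^3\times\cA^3$ to $\cA^3$, for $M$ near $M_*$ and $\mu$ in
any fixed ball. If $M_*$ does not depend on $y$, no smallness of $\sigma_*$ is
needed.
\end{proposition}

\begin{proof}
\emph{Expansion.} For $\omega\in S^2$, the function
$\cK((\widehat M_*(y,\tilde y)+\zeta)\omega)$ is bounded and holomorphic in
$(y,\tilde y,\zeta)$ on a complex neighborhood of
$\bar B\times\bar B\times\{0\}$, uniformly in $s$ and $\omega$. Here $\zeta$ is a
$3\times3$ matrix. Cauchy's estimates and (a) give
\[
\cK\big((\widehat M_*+\zeta)\omega\big)=\sum_{\nu\in\mathbb N_0^9}\sum_{l\ge0}
S_{\nu l}(y,\tilde y;\omega)\zeta^\nu,\qquad
|S_{\nu l}|\le C^{|\nu|+1}e^{-cl}.
\]
Each $S_{\nu l}$ is a polynomial of degree at most $l$ in $(y,\tilde y)$,
continuous in $(s,\omega)$ and odd in $\omega$. The constant $c$ does not depend
on $\sigma_*$. If $M_*$ does not depend on $y$, only $l=0$ occurs.

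Substitute $\zeta=\widehat M-\widehat M_*$ in \eqref{Gdef} and write
$\xi=y-\tilde y$. Up to the factor $-G$, the term with indices $(\nu,l)$ is the
value, at $P_0=\mu$ and at entries $P_i$ of $M-M_*$, of
\[
\mathcal T(P_0,\dots,P_{|\nu|})(y)=\int_B
S_{\nu l}\Big(y,\tilde y;\frac{\Lambda\xi}{|\Lambda\xi|}\Big)P_0(\tilde y)
\prod_{i\ge1}\widehat P_i(y,\tilde y)\,\frac{d\tilde y}{|\Lambda\xi|^2}.
\]
We verify the hypotheses of Lemma \ref{L:transfer} for this operator.

\emph{Size.} Integrating first in the horizontal variables,
\[
\int_{|\xi|\le2}\frac{d\xi}{|\Lambda\xi|^2}
\le\pi\int_{-2}^2\log\Big(1+\frac4{\e^2z^2}\Big)dz\le C\log\frac2\e .
\]
For fixed $\xi$, the factors $P_0(y-\xi)$ and $\widehat P_i(y,y-\xi)$ are
translates of $P_0$ and averages of translates of $P_i$. Since $B$ is convex,
their $L^2$ and $L^\infty$ norms on $B\cap(B+\xi)$ are at most those of $P_0$
and $P_i$ on $B$. By Minkowski's inequality, $\mathcal T/\log(2/\e)$ satisfies
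the required bound with $C_{\mathcal T}=C^{|\nu|+1}e^{-cl}$.

\emph{Degree.} Let the $P_i$ be polynomials, and put $\tilde y=y-\tau\omega$.
Let $\tau_-<0<\tau_+$ be the roots of $|y-\tau\omega|^2=1$. In polar
coordinates
\[
\mathcal T=\int_{S^2}\int_0^{\tau_+}P(y,y-\tau\omega;\omega)\,d\tau\,
\frac{d\omega}{|\Lambda\omega|^2},
\]
where $P(y,\tilde y;\omega)$ is odd in $\omega$ and is a polynomial of degree at
most $n=l+\sum\deg P_i$ in $(y,\tilde y)$. The substitution
$(\tau,\omega)\to(-\tau,-\omega)$ gives the same formula with $\tau_-$ in place
of $\tau_+$. The average of the two formulas involves the roots only through the
sums $\tau_+^j+\tau_-^j$. Since
\[
\tau_++\tau_-=2y\cdot\omega,\qquad \tau_+\tau_-=|y|^2-1,
\]
such a sum is a polynomial of degree at most $j$ in $y$. Thus
$\mathcal T\in\cP_{n+1}$.

By Lemma \ref{L:transfer}, the term $(\nu,l)$ of $\cG/\log(2/\e)$ is a
multilinear map on $\cA^3$ of norm at most $C^{|\nu|+1}e^{(3\sigma_*-c)l}$. For
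$3\sigma_*<c$ the sum over $l$ converges. We obtain a power series in $M-M_*$,
linear in $\mu$, with uniform bounds and a uniform radius of convergence.
\end{proof}

\section{Global Existence}\label{S:ex}

We solve an evolution system without imposing incompressibility, and then show
that this constraint propagates.

\subsection{The Evolution System}

The unknowns are $\Psi=(\phi,h,k,\rho)$ and $u=(v,u_3)$, with $v\in\R^2$. Define
$U=(U',U_3)$ by
\begin{equation}\label{U}
U'=(D\phi)^{-1}(v-\bar v),\qquad
JU_3=\overline{z\gamma}-\cI\gamma-J\,y'\cdot(D\phi)^{-1}\overline{\partial_zv},
\end{equation}
where, by the Piola identity,
\begin{equation}\label{gamma}
\gamma:=\dv_{y'}(JU')=\sum_{i,j=1}^2(\operatorname{cof}D\phi)_{ij}\,
\partial_j\big(k(v_i-\bar v_i)\big).
\end{equation}
Thus $U$ contains only first derivatives of the unknowns. The frame evolves by
\begin{equation}\label{frameeq}
\partial_s\phi=\bar v,\qquad
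\partial_sk=-k\tr\big(D\bar v(D\phi)^{-1}\big),\qquad
\partial_sh=\bar u_3-\e\,\overline{U\cdot\nabla(kz)} .
\end{equation}
Let $\mathsf n$ be the third row of $M^{-1}$, and $N=Du\,\diag(1,1,0)M^{-1}$.
Then $D_Yu=N+\e^{-1}\partial_zu\otimes\mathsf n$, so
\begin{equation}\label{trsq}
\tr\big((D_Yu)^2\big)=\tr(N^2)+2\e^{-1}\mathsf n\cdot N\partial_zu
+(\dv_Yu-\tr N)^2 .
\end{equation}
Accordingly we set
\begin{equation}\label{Q}
Q=2\,\mathsf n\cdot N\partial_zu+\e\big[\tr(N^2)+(3/s-\tr N)^2-3/s^2\big],
\end{equation}
and, with $K=J\rho^{-1}M^{-1}M^{-\top}$, we define $q$ by
\begin{equation}\label{q}
-\nabla_\e\cdot(K\nabla_\e q)=J\big(Q+4\pi G\rho/s\big),\qquad
q|_{\partial B}=0 .
\end{equation}
The evolution system consists of \eqref{dyn} and \eqref{frameeq}, with $U$ and
$q$ given by \eqref{U} and \eqref{q}. Since $\dv_Y\cG=-4\pi G\rho/\e$, its
solutions satisfy, by \eqref{chain},
\begin{equation}\label{divacc}
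\e\dv_Y(\bD u)=Q .
\end{equation}

\subsection{The Fixed Point}

Let $s_0=1/T$, $I=(0,s_0]$, $w=s^{1/2}u$ and $\kappa=s^{-1/2}\log(2/\e)$. Choose
$\sigma$ as in Lemma \ref{L:int}. Then $\kappa_0\le CT^{-1/2}\log T$. By
\eqref{udata}, the initial value of $w$ satisfies $|w_0|_a\le R$.

Let $M_*$ and $K_*$ be the values of $M$ and $K$ at $\Psi=\Psi_*$, $\e=0$. The
matrix $\widehat M_*$ is block triangular. Its diagonal blocks have positive
symmetric part, so it is invertible. Fix $\sigma_*$, depending only on $a$ and
$\Psi_*$, so small that \eqref{embed} and Propositions \ref{P:p} and \ref{P:g}
apply and that $M_*^{-1},\rho_*^{-1}\in\cA^3$. Then $\|w_0\|_4\le C_aR$. Consider
the set
\[
\mathbb B=\{\|\Psi-\Psi_*\|_4\le r_1,\ \|w\|_4\le C_aR+1\},
\]
with $\phi,h,k$ independent of $z$. On $\mathbb B$,
$\|M-M_*\|_3+\|K-K_*\|_3\le C(r_1+s_0^3)$. We take $r_1$ and $s_0$ small enough
for both propositions.

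The following are regular maps from $\mathbb B$ to $\cA^3$:
\begin{equation}\label{reg}
s^{1/2}U,\qquad sQ,\qquad \nabla_\e(sq),\qquad \cG[M,\rho J]/\log(2/\e).
\end{equation}
For the first, note that $U$ is linear in $v$, and use \eqref{gamma} and Lemma
\ref{L:der}. For the second, $\e=s^3$ makes $sQ$ a polynomial in $Dw$ and
$M^{-1}$ with coefficients bounded in $s$. The last two follow from Propositions
\ref{P:p} and \ref{P:g}. The system therefore has the form
$\partial_s\Psi=\kappa F_1$, $s^{1/2}\partial_su=\kappa F_2$, with
$F_1,F_2:\mathbb B\to\cA^3$ regular. Equivalently,
\[
\Psi(s)=\Psi_0+\int_{s_0}^s\kappa F_1\,ds',\qquad
w(s)=\Big(\frac s{s_0}\Big)^{1/2}w_0
+\int_{s_0}^s\Big(\frac s{s'}\Big)^{1/2}\kappa F_2\,ds'.
\]
Here $s\le s'\le s_0$. By Lemma \ref{L:int}, the integral terms have size and
Lipschitz constant at most $C\kappa_0$ in $\cA^4$. For $r$ small and $T_0$
large, the right side is a contraction of $\mathbb B$. Its fixed point solves the
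evolution system on $(0,s_0]$, and
\begin{equation}\label{bounds}
\|\Psi-\Psi_0\|_4\le C\kappa_0,\qquad \|w\|_4\le C_aR+C\kappa_0 .
\end{equation}

\subsection{Propagation of the Constraints}

\begin{lemma}\label{L:kin}
The field $U$ is tangent to $\partial B$. Moreover $\dv_Y(\bD\Theta)=3/s$, and
$u-\bD\Theta=fe_3$ for a function $f$ with $\bar f=0$.
\end{lemma}

\begin{proof}
Put $W=JU$. By \eqref{U}, $\partial_zW_3=-\gamma$, so $\dv W=0$. In the notation
\eqref{trace}, $W_3^o=-\bar\gamma$ and $W_3^e=-y'\cdot(W')^o$. Taking the
horizontal divergence of $\int_{-\ell}^\ell W'dz=0$ gives
$y'\cdot(W')^e=\ell^2\bar\gamma$. Hence, at $z=\pm\ell$,
\[
y\cdot W=\big(y'\cdot(W')^e+\ell^2W_3^o\big)
\pm\ell\big(y'\cdot(W')^o+W_3^e\big)=0 .
\]
Let $\chi(s):\bar B\to\bar B$ be the flow of $U$, with $\chi(s_0)$ the identity.
By \eqref{frameeq}, $\partial_sJ=0$. Together with $\dv(JU)=0$, this shows that
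$\chi$ preserves $J\,dy$. Thus $\det D(\Theta\circ\chi)=s^3J(y)$, which gives
$\dv_Y(\bD\Theta)=3/s$.

The horizontal part of $\bD\Theta$ is $\bar v+D\phi\,U'=v$. Since
$\overline{U'}=0$, its vertical part has average
$\partial_sh+\e\overline{U\cdot\nabla(kz)}=\bar u_3$.
\end{proof}

Let $d=\dv_Yu-3/s$. Lemma \ref{L:kin} gives $d=\partial_{Y_3}f$, that is,
$f=\e k\,\cI d$. The operator $\bD$ is the material derivative for the velocity
$u-fe_3$ in the variable $Y$. Therefore
\[
\bD\dv_Yu=\dv_Y(\bD u)-\tr\big((D_Yu)^2\big)+\nabla_Yf\cdot\partial_{Y_3}u .
\]
Using \eqref{trsq}, \eqref{Q} and \eqref{divacc}, we obtain
\[
\bD d=-(6/s-2\tr N+d)\,d+\nabla_Y(\e k\,\cI d)\cdot\partial_{Y_3}u,
\qquad d(s_0)=0 .
\]
Fix $s_1>0$. On $[s_1,s_0]$ the function $d$ is uniformly analytic, and
$\partial_sd$ is a linear combination of $d$, $\cI d$ and their first spatial
derivatives with uniformly analytic coefficients. Take a smaller $\sigma_*$ for
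which \eqref{embed} applies to all these functions. On a subinterval of length
$\tau$ at whose right endpoint $d$ vanishes, Lemma \ref{L:der} and Lemma
\ref{L:int} with $\kappa=1$ give $\|d\|_4\le C\tau\|d\|_4$, with $C$ independent
of the subinterval. Finitely many steps give $d=0$ on $[s_1,s_0]$. Hence
$d=f=0$ on $(0,s_0]$, and \eqref{kin} holds.

For small $r_1$, $D\phi+D\phi^\top$ and $k$ are uniformly positive, so
$\Theta(s)$ is an embedding. Thus
\[
X(t,y)=t\,\Theta(s,\chi(s,y))
\]
is the flow map of an analytic solution on $[T,\infty)$. Since
$\widehat{D\Theta}$ is invertible at each time, uniqueness follows from
Proposition \ref{P:local}(ii).

\section{Asymptotics and Proof of Theorem \ref{T1}}\label{S:as}

Define
\[
\bb=s\bD u=\cG-\rho^{-1}M^{-\top}\nabla_\e(sq),\qquad\text{so that}\qquad
\partial_t^2X=t^{-2}\,\bb\circ\chi .
\]
By \eqref{reg}, $\bb/\log(2/\e)$ is bounded in $\cA^3$ independently of $T$. With
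\eqref{bounds}, this proves (i).

From now on the constants in $O(\cdot)$ may depend on $T$, and pointwise bounds
hold in every $C^j(\bar B)$. The equation gives $\partial_su=O(s^{-1}|\log s|)$.
Hence $u$ and $U$ are $O(\log^2s)$, and $Q=O(\log^4s)$. It follows that $\Psi$
and $\chi$ have limits $\Psi_\infty$ and $\chi_\infty$ as $s\to0$, with errors
$O(s\log^2s)$. The map $\chi_\infty$ is a diffeomorphism of $\bar B$, and
$\Theta_\infty=(\phi_\infty,h_\infty)$ embeds the closed unit disc. Write
$\mu=\rho J$, and let $\mu_\infty>0$ be its limit.

\emph{Proof of (iii).} By \eqref{Q}, $|sQ|\le C(s^2+\|w(s)\|_{C^1}^2)$ with $C$
independent of $T$ and $R$. The right side tends to $0$ with $s$. By
\eqref{bounds}, it is small for all $s$ if $R$ is small and $T_0$ is large. In
either case the right side of \eqref{q} is positive when $G>0$. The strong
maximum principle and Hopf's lemma give (iii).

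\emph{Proof of (ii).} We first show that $\bb$ is nearly independent of $z$. Let
$i=1,2$. Since $\cG$ is a gradient in $Y$,
\[
\partial_z\cG\cdot\partial_i\Theta=\partial_i\cG\cdot\partial_z\Theta
=O(\e|\log s|).
\]
Next, $(\cG-\bb)\cdot\partial_i\Theta=\e\rho^{-1}\partial_i(sq)=O(\e)$ by
Proposition \ref{P:p}, and $\partial_z\partial_i\Theta=O(\e)$. Hence
$\partial_z\bb\cdot\partial_i\Theta=O(\e|\log s|)$. Finally \eqref{divacc} gives
$\mathsf n\cdot\partial_z\bb=sQ+O(\e|\log s|)$. The vectors
$\partial_1\Theta,\partial_2\Theta,\mathsf n$ are uniformly independent, so
\begin{equation}\label{bz}
\bb-\bar\bb=O(s\log^4s).
\end{equation}

Now test $\mu\bb$ against a $C^1$ function $\psi(y')$. By \eqref{chain} and
$q|_{\partial B}=0$, the pressure contributes
$\int_BsqJM^{-\top}\nabla_\e\psi\,dy=O(\e)\|\psi\|_{C^1}$. Since $\cK$ is odd,
gravity contributes
\[
-\frac G2\iint(\psi-\tilde\psi)\,\cK(\Theta-\tilde\Theta)\,\mu\tilde\mu\,
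dy\,d\tilde y .
\]
Let $\mathcal L(\psi)$ be this expression with $\Theta_\infty,\mu_\infty$ in place
of $\Theta,\mu$, and put $\tau=|y'-\tilde y'|$. The vectors
$\Theta-\tilde\Theta$ and $\Theta_\infty-\tilde\Theta_\infty$ have length at
least $c\tau$, and they differ by $O(\tau s\log^2s+\e)$. So the two integrands
differ by at most
\[
C\|\psi\|_{C^1}\,\tau^{-1}\big(s\log^2s+\min\{1,\e/\tau\}\big),
\]
whose integral is $O(s\log^2s)\|\psi\|_{C^1}$. With \eqref{bz}, we conclude that
\begin{equation}\label{weak}
\int_B\psi\,\bar\bb(s)\,\mu_\infty\,dy
=\mathcal L(\psi)+O(s\log^4s)\|\psi\|_{C^1}.
\end{equation}

For $s/2\le s'\le s$, subtract \eqref{weak} at $s$ and $s'$, taking for $\psi$
the components of $\bar\bb(s)-\bar\bb(s')$. This gives
$\|\bar\bb(s)-\bar\bb(s')\|_{L^2}^2\le Cs|\log s|^5$. All derivatives of
$\bar\bb$ are $O(|\log s|)$, so interpolation yields
$\bar\bb(s)-\bar\bb(s')=O(s^{1/3})$ in every $C^j$. Summing over dyadic
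intervals,
\[
\bb(s,y)=\bb_\infty(y')+O(s^{1/3}),\qquad
\int_B\psi\,\bb_\infty\mu_\infty\,dy=\mathcal L(\psi).
\]
Set $V=\Theta_\infty\circ\chi_\infty$ and $\Gamma=\bb_\infty\circ\chi_\infty$.
Then $X/t\to V$ and $\partial_t^2X=t^{-2}\Gamma+O(t^{-7/3})$. Two integrations
give \eqref{scat}. Since $\chi_\infty$ carries $\mathsf m$ to $\mu_\infty dy$, we
also obtain \eqref{Gamma}. \qed

\section{Proof of Theorem \ref{T2}}\label{S:st}

Rotating space and labels, assume that $A(t)/t\to\diag(b_1,b_2,0)$ with
$b_1,b_2>0$. Factor $A(T)=TLO$, where $L$ is lower triangular with positive
diagonal and $O\in SO(3)$. As $T\to\infty$ we have
$LL^\top\to\diag(b_1^2,b_2^2,0)$, and hence $L\to\diag(b_1,b_2,0)$. Moreover
$T^3L_{33}=(L_{11}L_{22})^{-1}$. Thus $y\mapsto TLy$ has the form of $X_0$ in
Theorem \ref{T1}, with a profile converging to
\[
\Psi_*=\big((b_1y_1,b_2y_2),\ 0,\ (b_1b_2)^{-1},\ 1\big).
\]
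For the ellipsoid, the function on the left of \eqref{udata} is $Z(T)O^{-1}y$.
This is $O(T^{-3/4})$ by Lemma \ref{L:A}.

Now consider perturbed data, and let $\delta\to0$ with $T$ fixed. By Proposition
\ref{P:local}(i), the solution exists on $[0,T]$, and
$\Xi=(TL)^{-1}X(T,O^{-1}\cdot)$ tends to the identity. Lemma \ref{L:normal} gives
$\Omega(T)=TL\Sigma(B)$ with $\Sigma$ tending to the identity, and $TL\Sigma$
again has the form of $X_0$. The relabeling map
$X(T)^{-1}\circ TL\Sigma=O^{-1}\Xi^{-1}\Sigma$ tends to $O^{-1}$. Therefore the
profile and the velocity at time $T$, in the new labels, converge to those of the
ellipsoid. All these limits hold on a set $B_{a_1}$, where $a_1$ depends on $a$
but \emph{not on $T$}.

Take $r,T_0,C$ from Theorem \ref{T1} for $\Psi_*$, $a_1$ and $R=1$. Fix
$T\ge T_0$ so large that the ellipsoid satisfies the hypotheses with $r/2$ and
$R/2$, and that
\[
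C\int_T^\infty t^{-2}\log t\,dt+\sup_{t\ge T}|A'(t)-A'(T)|\le\eta/2 .
\]
This is possible because $A'$ converges, by Lemma \ref{L:A}. Then choose
$\delta$ so small that the perturbed solution satisfies the hypotheses at time
$T$, and that $|\partial_tX-A'y|\le\eta/2$ on $[0,T]$. Theorem \ref{T1} continues
the solution for all time, and part (i) gives the bound for $t\ge T$. On $[0,T]$
the map $X(t)$ is $C^1$ close to $A(t)y$, so $\widehat{DX}$ is invertible and
Proposition \ref{P:local}(ii) gives uniqueness there too. \qed

\appendix

\section{Finite Time Theory}

\begin{proposition}\label{P:local}
(i) For each $a>0$ there is $a'>0$ with the following property. Let $A$ solve
\eqref{ODE} and let $T<\infty$. For $\delta$ small, data with divergence free
velocity satisfying \eqref{close} generate an analytic solution on $[0,T]$, with
\[
|X-Ay|_{a'}+|\partial_tX-A'y|_{a'}\le C_T\delta .
\]
(ii) Suppose that two analytic solutions have the same data at time $t_0$, and
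that $\Omega(t_0)$ has an analytic parametrization $X_0$ with
$\det\widehat{DX_0}>0$ on $\bar B\times\bar B$. Then they agree for a short time
after $t_0$.
\end{proposition}

\begin{proof}
Use Lagrangian coordinates, with $\e=1$, $M=DX$, $J=\det M$,
$K=J\rho_0^{-1}M^{-1}M^{-\top}$ and $\rho_0=\varrho\circ X$. An analytic solution
satisfies
\begin{gather*}
\partial_t^2X=\mathcal F(X,\partial_tX,\rho_0)
:=-\rho_0^{-1}M^{-\top}\nabla p+\cG[M,\rho_0J],\\
-\dv(K\nabla p)=J\big[\tr\big((D\partial_tX\,M^{-1})^2\big)+4\pi G\rho_0\big],
\qquad p|_{\partial B}=0 .
\end{gather*}
Conversely, these equations imply that $\dv\bu$ is constant along particle
paths. So they are equivalent to \eqref{EP}--\eqref{BC} for divergence free data.
By Lemma \ref{L:der} and Propositions \ref{P:p} and \ref{P:g}, $\mathcal F$ is
regular from $\cA^4$ to $\cA^3$ near each of the base points used below. Let
$\mathcal J$ denote integration from the initial time, and choose $\sigma$ as in
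Lemma \ref{L:int} with $\kappa=1$.

(i) The base point is $(Ay,A'y,1)$. Here $M_*$ and $K_*$ do not depend on $y$, so
$\sigma_*$ need only be small in terms of $a$. Write
$X=Ay+\xi_0+t\xi_1+\mathcal J^2f$, where $\xi_0,\xi_1$ are the initial
perturbations. We solve $A''y+f=\mathcal F$ for $f\in\cA^3$ by the implicit
function theorem.

The linearization in $f$ is $\Id-L_1\mathcal J^2-L_2\mathcal J$, where $L_1$ and
$L_2$ are the derivatives of $\mathcal F$ in its first two arguments. They act at
each time separately, and $L_1:\cA^4\to\cA^3$ is bounded. Moreover
$L_2\xi=-A^{-\top}\nabla p_1$, where $p_1|_{\partial B}=0$ and
\[
-\dv(K_*\nabla p_1)=2\tr(D\xi\,A^{-1}A'A^{-1})=2\dv(A^{-1}A'A^{-1}\xi).
\]
Thus $L_2$ is bounded on $\cA^3$ by Proposition \ref{P:p}. Pass to the equivalent
norms $\|e^{-\lambda t}\cdot\|_m$. The bounds for $L_1$ and $L_2$ are unchanged.
The operator $\mathcal J$ has norm at most $1/\lambda$ on $\cA^3$, and at most
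$CT$ from $\cA^3$ to $\cA^4$. For large $\lambda$ the linearization is therefore
invertible. The estimate follows from \eqref{embed}.

(ii) Label both flows by $X_0$, and take the common data as base point. Choose
$\sigma_*$ small for both solutions. On $[t_0,t_0+\tau]$ they lie within
$O(\tau)$ of the base point in $\cA^4$. By Lemma \ref{L:int}, the difference $f$
of their accelerations satisfies $\|f\|_3\le C\tau\|f\|_3$. Hence $f=0$ for small
$\tau$.
\end{proof}

\section{Normal Form of the Domain}

\begin{lemma}\label{L:normal}
For each $a>0$ there is $a'>0$ such that, if $|\Xi-y|_a$ is small, then
$\Xi(B)=\Sigma(B)$ for a map of the form
\[
\Sigma(y)=\big(\phi_1(y'),\ h_1(y')+k_1(y')z\big).
\]
Moreover $|\Sigma-y|_{a'}\to0$ as $|\Xi-y|_a\to0$.
\end{lemma}

\begin{proof}
The function $\Phi=\Xi^{-1}\cdot\Xi^{-1}-1$ is holomorphic on $B_{a/2}$ and close
to $x\cdot x-1$ there. The set $\Xi(B)$ consists of the real points where
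$\Phi<0$. Fix $\tau>0$ small in terms of $a$. For $x'$ in the complex
$\tau$-neighborhood of the unit disc, let $\mathcal D\subset\mathbb C$ be the
union of the discs of radius $\tau$ centered at $\pm(1-x'\cdot x')^{1/2}$. Then
$\{x'\}\times\overline{\mathcal D}\subset B_{a/2}$, and $|x\cdot x-1|\ge\tau^2$
when $x_3\notin\mathcal D$.

By Rouch\'e's theorem, $\Phi(x',\cdot)$ has exactly two zeros $z_\pm$ in
$\mathcal D$. By the residue formula,
\[
m=\tfrac12(z_++z_-),\qquad
\lambda=\big(x'\cdot x'+\tfrac14(z_+-z_-)^2\big)^{1/2}
\]
are holomorphic in $x'$, real for real $x'$, and close to $0$ and $1$
respectively. Put
\[
\Phi_1=(x_3-z_+)(x_3-z_-)=(x_3-m)^2+x'\cdot x'-\lambda^2 .
\]
The quotient $\Phi/\Phi_1$ is close to $1$ outside $\mathcal D$, and hence inside
by the maximum principle. So $\Xi(B)$ is the real set $\{\Phi_1<0\}$. The map
$x\mapsto(x',x_3-m(x'))/\lambda(x')$ is close to the identity and takes this set
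onto $B$. Its inverse is the required $\Sigma$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BMSW} L. Bieri, S. Miao, S. Shahshahani, S. Wu, On the motion of a
self-gravitating incompressible fluid with free boundary, Comm. Math. Phys. 355
(2017).
\bibitem{Cha} S. Chandrasekhar, \emph{Ellipsoidal Figures of Equilibrium}, Yale
University Press, 1969.
\bibitem{CWZZ} Q. Chen, D. Wei, P. Zhang, Z. Zhang, Nonlinear inviscid damping for
2-D inhomogeneous incompressible Euler equations, arXiv preprint (2023).
\bibitem{CS} D. Coutand, S. Shkoller, Well-posedness of the free-surface
incompressible Euler equations with or without surface tension, J. Amer. Math.
Soc. 20 (2007).
\bibitem{Dir} G. Lejeune Dirichlet, Untersuchungen \"uber ein Problem der
Hydrodynamik, J. Reine Angew. Math. 58 (1861).
\bibitem{DR} J. Duchon, R. Robert, Global vortex sheet solutions of Euler
equations in the plane, J. Differential Equations 73 (1988).
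\bibitem{Dys} F. W. Dyson, The potentials of ellipsoids of variable densities,
Quart. J. Pure Appl. Math. 25 (1891).
\bibitem{Ebin} D. Ebin, The equations of motion of a perfect fluid with free
boundary are not well posed, Comm. Partial Differential Equations 12 (1987).
\bibitem{Fer} N. M. Ferrers, On the potentials of ellipsoids, ellipsoidal shells,
elliptic laminae and elliptic rings of variable densities, Quart. J. Pure Appl.
Math. 14 (1877).
\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, Global solutions for the gravity
water waves equation in dimension 3, Ann. of Math. 175 (2012).
\bibitem{Gra} M. Grassin, Global smooth solutions to Euler equations for a perfect
gas, Indiana Univ. Math. J. 47 (1998).
\bibitem{HJ1} M. Had\v zi\'c, J. Jang, Expanding large global solutions of the
equations of compressible fluid mechanics, Invent. Math. 214 (2018).
\bibitem{HJ2} M. Had\v zi\'c, J. Jang, A class of global solutions to the
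Euler--Poisson system, arXiv:1712.00124.
\bibitem{HJL} M. Had\v zi\'c, J. Jang, K. M. Lam, Nonradial stability of expanding
Goldreich--Weber stars, arXiv:2212.11420.
\bibitem{KS} D. Khavinson, H. S. Shapiro, Dirichlet's problem when the data is an
entire function, Bull. London Math. Soc. 24 (1992).
\bibitem{Lin} H. Lindblad, Well-posedness for the motion of an incompressible
liquid with free surface boundary, Ann. of Math. 162 (2005).
\bibitem{LN} H. Lindblad, K. H. Nordgren, A priori estimates for the motion of a
self-gravitating incompressible liquid with free surface boundary,
arXiv:0810.4517.
\bibitem{Nis} T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom.
12 (1977).
\bibitem{Nor} K. H. Nordgren, \emph{Well-posedness for the equations of motion of
an inviscid, incompressible, self-gravitating fluid with free boundary}, Ph.D.
thesis, UC San Diego, 2008.
\bibitem{Ovs} L. V. Ovsyannikov, A nonlinear Cauchy problem in a scale of Banach
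spaces, Soviet Math. Dokl. 12 (1971).
\bibitem{Ric} C. Rickard, Global solutions to the compressible Euler equations
with heat transport by convection around Dyson's isothermal affine solutions,
arXiv preprint (2020).
\bibitem{Rie} B. Riemann, Ein Beitrag zu den Untersuchungen \"uber die Bewegung
eines fl\"ussigen gleichartigen Ellipsoides, Abh. K\"onigl. Ges. Wiss.
G\"ottingen 9 (1861).
\bibitem{Serre} D. Serre, Solutions classiques globales des \'equations d'Euler
pour un fluide parfait compressible, Ann. Inst. Fourier 47 (1997).
\bibitem{SS} S. Shkoller, T. Sideris, Global existence of near-affine solutions to
the compressible Euler equations, Arch. Ration. Mech. Anal. 234 (2019).
\bibitem{Sic} J. Siciak, On some extremal functions and their applications in the
theory of analytic functions of several complex variables, Trans. Amer. Math.
Soc. 105 (1962).
\bibitem{Sid} T. Sideris, Global existence and asymptotic behavior of affine
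motion of 3D ideal fluids surrounded by vacuum, Arch. Ration. Mech. Anal. 225
(2017).
\bibitem{Sul} I. Suleiman, A well-posedness theory for the 2D inhomogeneous
incompressible Euler equations and a class of global-in-time solutions,
arXiv:2610.30096.
\bibitem{Wu99} S. Wu, Well-posedness in Sobolev spaces of the full water wave
problem in 3-D, J. Amer. Math. Soc. 12 (1999).
\bibitem{Wu11} S. Wu, Global wellposedness of the 3-D full water wave problem,
Invent. Math. 184 (2011).
\end{thebibliography}
\end{document}
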